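\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Sym}{\mathcal S}
\newcommand{\Mon}{\mathcal C}
\newcommand{\FF}{\mathbb F}
\newcommand{\gibbs}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathrm d}

\title{A vertical phase boundary for the biased spin glass\\on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We locate the end of the spin-glass phase of the biased $\pm J$ Ising model on the random $d$-regular graph, for every even $d\ge4$ and every positive temperature up to the spin-glass temperature. Let the couplings have mean $\theta$. The free energy equals that of the unbiased model when $(d-1)\theta^2\le1$ and is strictly larger when $(d-1)\theta^2>1$. The ferromagnetic susceptibility diverges at the threshold with exponent one. The phase boundary is therefore the vertical line through the Nishimori point, and the reentrance found in replica-symmetric calculations does not occur. The main step is a sparse form of Toulouse's marginality identity: at the minimizer of the M\'ezard--Parisi functional, the linearized cavity recursion has the eigenvalue $(d-1)^{-1/2}$, and a uniform field excites its eigenvector. Odd degrees and zero temperature are not covered. Above the threshold we prove that the free energy increases, but not that the ordinary magnetization is nonzero.
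\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{The question}

Let $G$ be a random $d$-regular graph on $N$ vertices, and give its edges independent couplings $J_e\in\{\pm1\}$ with mean $\theta\in[0,1]$. The free energy at inverse temperature $\beta$ in a field $h$ is
\[
F_N(\theta,h)=\frac1N\E\log\sum_{\sigma\in\{\pm1\}^N}\exp\Bigl(\beta\sum_{uv\in G}J_{uv}\sigma_u\sigma_v+h\sum_v\sigma_v\Bigr).
\]
This is the spin glass on the Bethe lattice~\cite{Thouless,MP}. Put
\[
t=\tanh\beta,\qquad \theta_*=(d-1)^{-1/2}.
\]
The unbiased model leaves its paramagnetic phase at $t=\theta_*$. The Nishimori line $t=\theta$ meets this transition at the multicritical point $\theta=t=\theta_*$. Gauge symmetry shows that a bias $\theta\le\theta_*$ has no effect on the free energy at any temperature. How much bias does the spin-glass phase tolerate when $t>\theta_*$?

The replica-symmetric answer is that it tolerates more than $\theta_*$. Carlson, Chayes, Chayes, Sethna and Thouless~\cite{CCCST} proved that magnetized solutions of the replica-symmetric recursion bifurcate along a curve that bends toward larger bias; see also~\cite{KT}. On the random graph, however, this recursion is not expected to be valid in the spin-glass phase. Castellani, Krzakala and Ricci-Tersenghi~\cite{CKR} asked for the exact boundary. For $d=3$ at zero temperature they found that one step of replica symmetry breaking lowers the critical bias from $3/4$ to about $0.715$, while $\theta_*\approx0.707$. The exact solution is expected to need infinitely many steps, with a functional order parameter at each, and is not known in closed form.

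The question also has a statistical form~\cite{ZK}. After a random gauge transformation, the couplings are noisy observations of hidden signs. This is the censored block model, and $\theta_*$ is its Kesten--Stigum threshold. One asks whether a Gibbs measure that is too cold, and hence glassy, still responds to the hidden signs all the way down to this threshold.

\subsection{Main results}

Throughout the paper, $d\ge4$ is even, $\beta<\infty$ and $t\ge\theta_*$. Constants $c,C>0$ depend only on $d$ and $\beta$. We use the configuration model. The results pass to the uniform simple graph, because the logarithm of the partition function is concentrated and the probability of simplicity is bounded below. Write $m=N^{-1}\sum_v\sigma_v$.

\begin{theorem}[A vertical boundary]\label{thm:main}
The free energy $F_N(0,0)$ has a limit $f$, and the following hold.
\begin{enumerate}
\item[\textup{(a)}] If $\theta\le\theta_*$, then $F_N(\theta,0)\to f$, and $\E\gibbs{m^2}\to0$ at zero field.
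\item[\textup{(b)}] If $\theta>\theta_*$, then $\liminf_NF_N(\theta,0)>f$.
\end{enumerate}
\end{theorem}

The instability that ends the spin-glass phase is ferromagnetic. Define the lower susceptibility
\[
\chi_-(\theta)=\liminf_{h\downarrow0}\ \liminf_{N\to\infty}\frac{2\bigl(F_N(\theta,h)-F_N(\theta,0)\bigr)}{h^2},
\]
and define $\chi_+(\theta)$ in the same way with upper limits.

\begin{theorem}[Divergence of the susceptibility]\label{thm:chi}
For all $\theta<\theta_*$ sufficiently close to $\theta_*$,
\[
\frac{c}{\theta_*-\theta}\le\chi_-(\theta)\le\chi_+(\theta)\le\frac{C}{\theta_*-\theta}.
\]
The upper bound holds for every $\theta\in[0,\theta_*)$.
\end{theorem}

The order parameter behind Theorem~\ref{thm:main} is
\begin{equation}\label{eq:order}
\partial_\theta F_N(\theta,0)=\frac d2\,\E\operatorname{artanh}\bigl(t\gibbs{\sigma_u\sigma_v}_{G-e}\bigr),
\end{equation}
where $e=uv$ is a uniformly chosen edge. Its endpoints are far apart in $G-e$, so \eqref{eq:order} measures a long-range preference for alignment. It tends to zero for $\theta\le\theta_*$, and its integral over any interval $[\theta_*,\theta]$ stays bounded away from zero. The partition function is gauge invariant. Part~(b) therefore also says that its value, at any one temperature in our range, distinguishes the censored block model from pure noise for every $\theta>\theta_*$.

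\subsection{Relation to earlier work}

\paragraph{The fully connected model.} For the Sherrington--Kirkpatrick (SK) model, Toulouse~\cite{Toulouse} predicted a vertical boundary, and Pei~\cite{Pei} proved it. That proof follows a criterion of Dey and Kang~\cite{DK}: combine a quadratic envelope for the free energy in a field with the value of the zero-field susceptibility. The value comes from Lopatto's theorem~\cite{Lopatto} that the support of the Parisi measure has no gap at the origin. Lopatto excludes the gap by setting a shape property on the gap against the optimality conditions at its ends, and Pei gives a version based on convexity.

Section~\ref{sec:boundary} uses the same division into an envelope and a susceptibility, and Section~\ref{sec:marginal} is a counterpart of the gap argument. The SK proofs use the one-dimensional Parisi equation and the fact that the bias is a Curie--Weiss term. Neither is available at fixed degree.

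\paragraph{Diluted models.} The interpolation upper bound for prescribed degrees is due to Franz, Leone and Toninelli~\cite{FLT} and to Lelarge and Oulamara~\cite{LO}; see also~\cite{CP}. The M\'ezard--Parisi formula for Poisson degrees was proved in 2026~\cite{OAI,PanMP}. Panchenko~\cite{PanFdS} then showed that the Franz--De Sanctis identities imply the M\'ezard--Parisi structure of the spins. We use this theorem. Combining it with the cavity scheme of~\cite{ASS} on regular graphs is routine (Appendix~\ref{app}).

These results give no description of the minimizer. Marginal stability on the Bethe lattice has been discussed in the physics literature~\cite{Parisi}. Theorem~\ref{thm:main}(a) follows from known inequalities~\cite{Nishimori,AB,PW}. To our knowledge, part~(b) and Theorem~\ref{thm:chi} were not known for any degree at any temperature below the multicritical point.

\subsection{How the proofs go}

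\paragraph{Splitting a vertex.} When $d$ is even, a vertex can be cut into two halves with $d/2$ incoming messages each. The product of the messages in one half is again a message. The positivity that underlies interpolation for an edge therefore holds for a vertex as well. It makes the fourth derivative of the M\'ezard--Parisi functional nonpositive along segments, which forces the minimizer to be unique.

\paragraph{A marginal mode.} Optimize over finitely many levels of symmetry breaking, and consider the first level. The information carried by $j$ of the $d$ incoming messages at that level has a nonnegative fourth difference in $j$, after binomial averaging. Together with optimality of the Parisi parameter, this forces the linearized recursion to have an eigenvalue at least $\theta_*$.

\paragraph{Coupling to the field.} A uniform field could in principle be orthogonal to this mode. To exclude this, we show that the minimizer is a limit of log-supermodular messages. For those, a Perron--Frobenius argument bounds the overlap of the mode with the field from below, uniformly in the number of levels. The susceptibility then diverges at $\theta_*$, and a differential inequality turns the divergence into a gain of free energy at every larger bias.

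\subsection{Organization}

Section~\ref{sec:MP} sets up the functional and states its link to the finite graph, which is proved in Appendix~\ref{app}. Sections~\ref{sec:unique}--\ref{sec:marginal} concern the functional alone. Section~\ref{sec:boundary} proves the two theorems, and Section~\ref{sec:disc} lists open problems.

\section{The M\'ezard--Parisi functional}\label{sec:MP}

From now on we divide each edge weight by $2\cosh\beta$, so that it equals $(1+tJ_{uv}\sigma_u\sigma_v)/2$. This shifts $F_N$ by a constant.

\subsection{Messages}

A \emph{grid} $\zeta$ is a possibly empty sequence $0<\zeta_1<\dots<\zeta_r<1$. A \emph{message} on $\zeta$ is a measurable function $w(\omega,\sigma)$ of $\omega\in[0,1]^r$ and $\sigma=\pm1$, bounded away from $0$ and $\infty$. Define
\begin{equation}\label{eq:rec}
X_r=\log\sum_\sigma w(\omega,\sigma),\qquad X_{l-1}=\frac1{\zeta_l}\log\int_0^1 e^{\zeta_lX_l}\,\dd\omega_l,\qquad \psi(w)=X_0 .
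\end{equation}
Inserting a level on which $w$ does not depend leaves $\psi$ unchanged. So finitely many messages can always be put on a common grid. The definition also makes sense for $0<\zeta_1\le\dots\le\zeta_r\le1$. Such a sequence reduces to a grid if we merge equal exponents and average $w$ over the levels with exponent $1$.

The product $ww'$ is the pointwise product of \emph{independent} copies: its $l$th variable is the pair $(\omega_l,\omega_l')$. Powers are understood in the same way. Put
\[
w^*(\omega,\sigma)=w(\omega,-\sigma),\qquad K_uw(\omega,\sigma)=\sum_\tau\frac{1+u\sigma\tau}2\,w(\omega,\tau),\qquad K=K_t .
\]
Extend these operations and $\psi$ to formal linear combinations $a=\sum_ic_iw_i$. Identify $a$ with $a'$ when $\psi(ab)=\psi(a'b)$ for all $b$. The result is a commutative algebra $\A$, whose unit is the constant message $1$, and
\[
\psi(a^*)=\psi(a),\qquad \psi(a\cdot K_ub)=\psi(K_ua\cdot b).
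\]
Write $|a|=\sum_i|c_i|$ for the given representation, and let $\A_0$ consist of the elements with $\sum_ic_i=0$. An element is \emph{symmetric} if $a^*=a$ and \emph{odd} if $a^*=-a$. A \emph{trial} is a convex combination of messages.

Give $\omega$ the law with transition densities $e^{\zeta_l(X_l-X_{l-1})}$, and let $x(\omega)$ be the mean of $\sigma$ under the weights $w(\omega,\cdot)$. Realized on uniform variables, $\tilde w=(1+x\sigma)/2$ is the \emph{normal form} of $w$. Induction in \eqref{eq:rec} gives $\psi(ww')=\psi(w)+\psi(\tilde ww')$ for every message $w'$. The successive conditional laws of $x$ define its \emph{nested law}. This is a point of the compact space obtained from $[-1,1]$ by passing $r$ times to probability measures.

Let $(v_\alpha)$ be the weights of the Ruelle cascade with parameters $\zeta$, and let $x_\alpha$ be $x$ evaluated at independent uniform variables along the path to the leaf $\alpha$. Put
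\[
\Phi_k(w)(\alpha_1,\dots,\alpha_k)=\E[x_{\alpha_1}\cdots x_{\alpha_k}],
\]
which depends only on the genealogy of the leaves, and extend $\Phi_k$ linearly. For $0<u\le1$ set
\[
(a,b)_u=\sum_{k\ge1}\frac{u^k}k\,\E\gibbs{\Phi_k(a)\Phi_k(b)},\qquad \|a\|_u^2=(a,a)_u ,
\]
where the bracket samples the leaves from $(v_\alpha)$. We omit the subscript when $u=t$. Let $H$ be the Hilbert space completion for $\|\cdot\|$. A message and its normal form give the same point of $H$, the message $1$ gives $0$, and every trial has norm at most $C$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[\textup{(i)}] For messages, $\psi(w\cdot K_uw'^*)=\psi(w)+\psi(w')-\log2-(w,w')_u$. Hence $(a,b)_u=-\psi(a\cdot K_ub^*)$ for $a,b\in\A_0$.
\item[\textup{(ii)}] $(a,b)=(Ka,b)_1$, $\ \|a\|\le\|a\|_1$ and $\|Ka\|_1=\|a\|_{t^2}\le\sqrt t\,\|a\|$.
\item[\textup{(iii)}] For $a,a'\in\A_0$ and $b\in\A$, one has $(ab,a')_1=(a,a'b^*)_1$ and
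\begin{equation}\label{eq:tri}
\|ab\|_1\le|b|\,\|a\|_1,\qquad |\psi(aa'b)|\le|b|\,\|a\|_1\|a'\|_1 .
\end{equation}
\item[\textup{(iv)}] On a fixed grid, the point of $H$ given by a message is a continuous and injective function of its nested law.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Pass to normal forms. The cascade representation of \eqref{eq:rec}~\cite[Theorem~2.9]{PanBook} gives
\[
\psi(w\cdot K_uw'^*)=\E\log\sum_\alpha v_\alpha\frac{1-ux_\alpha x'_\alpha}2 .
\]
Expand the logarithm.

(ii) This follows from $\Phi_k(Ka)=t^k\Phi_k(a)$.

(iii) The adjoint rule follows from (i). For a message $w$ put $v=ww^*$. Then $\|aw\|_1^2\le\|a\|_1\|av\|_1$ and $\|av^n\|_1^2\le\|a\|_1\|av^{2n}\|_1$. Also $\|av^n\|_1^2=-\psi(aa^*v^{2n})=O(n)$. Iterating along $n=2^j$ gives $\|aw\|_1\le\|a\|_1$, and \eqref{eq:tri} follows.

(iv) Every genealogy has positive probability. The values of the $\Phi_k$ are the iterated moments of the nested law. They are continuous, and they determine the law by the Stone--Weierstrass theorem, applied level by level.
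\end{proof}

\subsection{The functional and its linearization}

For a symmetric trial $\nu$ define
\[
B(\nu)=\psi\bigl((K\nu)^d\bigr)-\frac d2\,\psi(\nu\cdot K\nu),\qquad R\nu=(K\nu)^{d-1},\qquad f=\inf_\nu B(\nu).
\]
Passing to normal forms does not change $B$. By Lemma~\ref{lem:basic}, $B$ and $R$ are Lipschitz for the norm of $H$. The linearization of the cavity recursion $R$ is $(d-1)T_\nu$, where
\[
T_\nu a=Ka\cdot(K\nu)^{d-2}\qquad(a\in\A_0).
\]
With $p=(K\nu)^{d/2-1}$ we have $(a,T_\nu b)=(Ka\cdot p,Kb\cdot p)_1$. So $T_\nu$ extends to a self-adjoint operator on $H$. It commutes with $*$ and satisfies
\begin{equation}\label{eq:T}
0\le(a,T_\nu a)\le\|a\|_{t^2}^2\le t\|a\|^2 .
\end{equation}
Let $H_\zeta$ be the closed span of the messages on $\zeta$. If $\nu$ is a message on $\zeta$, then $T_\nu$ preserves $H_\zeta$. It is compact there by \eqref{eq:T}, because each $\Phi_k$ takes values in a finite-dimensional space.

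The field is the message $e_h(\sigma)=e^{h\sigma}$, for which $\Phi_k(e_h)=\tanh^kh$. Hence $e_h-1=hs_0+O(h^2)$ in the norm $\|\cdot\|_1$, where $(s_0,a)_1=\Phi_1(a)$. The response of the recursion to the field is the odd vector
\[
s_\nu=s_0\cdot R\nu=\lim_{h\to0}h^{-1}(e_h-1)R\nu,\qquad\|s_\nu\|\le1 .
\]
From \eqref{eq:tri}, using a difference quotient for $s_0$, we get
\begin{equation}\label{eq:cont}
\|(T_\nu-T_{\nu'})a\|\le d\,|a|\,\|\nu-\nu'\|,\qquad \|s_\nu-s_{\nu'}\|\le C\|\nu-\nu'\|^{1/2}.
\end{equation}

\subsection{The link to the finite graph}

For an arbitrary trial $\nu$ put
\[
\bar\nu=\frac{\nu+\nu^*}2,\qquad \xi=\frac{\nu-\nu^*}2,\qquad \nu_\theta=\bar\nu+\theta\xi .
\]
Thus $\nu_\theta$ is the trial seen through a coupling of mean $\theta$.

\begin{proposition}[Cavity computation]\label{prop:cavity}
For each $N$ there are smooth functions $\FF_n(\theta,h)$ and random trials $\nu=\nu_{n,\theta,h}$ with the following properties. As $N\to\infty$, uniformly in $N/2\le n\le N$ and $\theta,h\in[0,1]$, one has $\FF_n/n=F_n+o(1)$ and
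\begin{gather}
\bigl|\FF_{n+1}-\FF_n-\E B(\bar\nu)\bigr|\le C\bigl(\E\|\xi\|^2+h^2\bigr)+o(1),\label{eq:c1}\\
\frac1n\partial_\theta\FF_n=\frac d2\,\E\|\xi\|^2+o(1),\qquad \frac1n|\partial_h\FF_n|\le C\bigl(\E\|\xi\|+h\bigr)+o(1),\label{eq:c2}\\
\E\bigl\|\nu-e_h(K\nu_\theta)^{d-1}\bigr\|^2=o(1).\label{eq:c3}
\end{gather}
For $\theta\le\theta_*$, changing $\theta$ by $O(1/N)$ changes $\partial_\theta\FF_n/n$ by $o(1)$. At $\theta=h=0$, the right side of \eqref{eq:c1} can be replaced by $o(1)$.
\end{proposition}

The proof is in Appendix~\ref{app}. The interpolation bound~\cite{FLT,LO} states that $\limsup_NF_N(0,0)\le B(\nu)$ for every symmetric trial $\nu$. Summing \eqref{eq:c1} at $\theta=h=0$ gives $F_N(0,0)\ge\frac12(F_{\lceil N/2\rceil}(0,0)+f)-o(1)$. Together these show that
\begin{equation}\label{eq:MP}
F_N(0,0)\to f .
\end{equation}

\section{Uniqueness of the minimizer}\label{sec:unique}

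Fix symmetric trials $\nu,\nu'$ in normal form. Put $\delta=\nu'-\nu$ and $p(u)=B(\nu+u\delta)$ for $u\in[0,1]$. This is a polynomial, and Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:p0}
p'(0)=-d\,(R\nu-\nu,\delta),\qquad p''(0)=d\bigl(\|\delta\|^2-(d-1)(\delta,T_\nu\delta)\bigr).
\end{equation}
The same formulas hold at $u=1$ with $\nu'$ in place of $\nu$.

\begin{lemma}[Segments]\label{lem:segment}
There is a measure $\Lambda$ on $[-1,1]^2$ with $\int|y-x|\,\dd\Lambda\le C$ such that
\begin{equation}\label{eq:p2}
p''(u)=d\|\delta\|^2-d(d-1)\int(y-x)^2\bigl(x+u(y-x)\bigr)^{d-2}\,\dd\Lambda(x,y).
\end{equation}
The second term is the second derivative of $\psi((K\nu+uK\delta)^d)$. In particular this function is concave, and so is $p''$.
\end{lemma}

\begin{proof}
Let $\gamma(i,j)=\psi((K\nu)^i(K\nu')^j)$. By Lemma~\ref{lem:basic}(i), $\psi(a^2)\le0$ for every symmetric $a\in\A_0$. So $\gamma$ is negative definite on the semigroup $\mathbb N_0^2$. Moreover $\gamma(i,j)+C(i+j)$ is bounded below.

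On an abelian semigroup with the identical involution, a negative definite function that is bounded below is the sum of a constant, a nonnegative additive function, and an integral of $1-\chi$ over bounded semicharacters $\chi$~\cite[Chapter~4, Theorem~3.20]{BCR}. Here this reads
\[
\gamma(i,j)=\gamma(0,0)+\alpha i+\alpha'j+\int_{[-1,1]^2}(1-x^iy^j)\,\dd\Lambda,\qquad\alpha,\alpha'\ge-C .
\]
The values at $(1,0)$ and $(0,1)$ give $\int(2-x-y)\,\dd\Lambda\le C$, which bounds $\int|y-x|\,\dd\Lambda$.

For a polynomial $q$, the polynomial $(y-x)^2q$ vanishes to second order at $(1,1)$. Hence
\[
\psi\bigl((K\delta)^2q(K\nu,K\nu')\bigr)=-\int(y-x)^2q\,\dd\Lambda .
\]
This gives \eqref{eq:p2}. Both concavity claims hold because $d$ is even.
\end{proof}

The recursion is thus an instance of the concave--convex procedure~\cite{YR}.

\begin{lemma}[Descent]\label{lem:descent}
$B(R\nu)\le B(\nu)-\frac d2\|R\nu-\nu\|^2$.
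\end{lemma}

\begin{proof}
Take $\nu'=R\nu$. The vertex term of $p$ is concave, and the edge term has second derivative $d\|\delta\|^2$. So $p(1)\le p(0)+p'(0)+\frac d2\|\delta\|^2$, and $p'(0)=-d\|\delta\|^2$.
\end{proof}

\begin{proposition}[Uniqueness]\label{prop:unique}
\begin{enumerate}
\item[\textup{(a)}] If $p'(0)=p'(1)=0$ and $p''(0),p''(1)\ge0$, then $\|\nu'-\nu\|=0$.
\item[\textup{(b)}] If $B(\nu),B(\nu')\le f+\varepsilon$ with $\varepsilon\le1$, then $\|\nu'-\nu\|^2\le C\varepsilon^{1/(2d-2)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By concavity $p''\ge0$ on $[0,1]$. Its integral is zero, so $p''\equiv0$. The coefficient of $u^{d-2}$ in \eqref{eq:p2} gives $y=x$ almost everywhere, and then $\|\delta\|=0$.

(b) Lemma~\ref{lem:descent} and \eqref{eq:p0} give $|p'(0)|,|p'(1)|\le C\sqrt\varepsilon$. Cubic Hermite interpolation gives
\[
f\le p(\tfrac12)=\frac{p(0)+p(1)}2+\frac{p'(0)-p'(1)}8+\int_0^1W(u)\,p''''(u)\,\dd u ,
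\]
with a fixed kernel $W$ that is positive on $(0,1)$. Since $p''''\le0$, we get $\int W|p''''|\le C\sqrt\varepsilon$. All norms on polynomials of degree at most $d-4$ are equivalent, so the leading coefficient satisfies $\int(y-x)^d\,\dd\Lambda\le C\sqrt\varepsilon$. H\"older's inequality between the exponents $1$ and $d$ gives $\int(y-x)^2\,\dd\Lambda\le C\varepsilon^{1/(2d-2)}$. Now integrate \eqref{eq:p2} over $[0,1]$.
\end{proof}

\section{Monotone messages}\label{sec:monotone}

\subsection{Two properties}

Call a message \emph{monotone} if each $\omega_l$ is uniform on a finite product of chains and $\log w$ is supermodular in $(\omega,\sigma)$. Call $w_1-w_0$ an \emph{ordered difference} if $\log w_y(\omega,\sigma)$ is supermodular jointly in $(y,\omega,\sigma)$, where $y\in\{0,1\}$.

Products and marginals of log-supermodular functions are log-supermodular~\cite{KR}. So $K$, and multiplication by a monotone message, preserve both notions.

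\begin{lemma}[Domination]\label{lem:dom}
If $w_1-w_0$ is an ordered difference and both messages have $|x|\le x_1<1$, then
\[
(1-x_1^2)\,\|w_1-w_0\|_1\le\Phi_1(w_1-w_0).
\]
\end{lemma}

\begin{proof}
Each $X_l$ in \eqref{eq:rec} is supermodular in $(y,\omega_1,\dots,\omega_l)$. By Holley's inequality~\cite{Holley}, the law of $\omega_l$ in the normal form increases stochastically with $(y,\omega_1,\dots,\omega_{l-1})$. Also $x$ increases with $(y,\omega)$. Coupling level by level, we realize the two normal forms on the same uniform variables with $x^{(0)}\le x^{(1)}$. Then
\[
|\Phi_k(w_1-w_0)|\le kx_1^{k-1}\,\E[x^{(1)}-x^{(0)}]=kx_1^{k-1}\,\Phi_1(w_1-w_0).
\]
Square, divide by $k$ and sum.
\end{proof}

Let $H_\zeta^{\rm sym}$ be the closed span of the symmetric messages on $\zeta$.

\begin{lemma}[Density]\label{lem:span}
The ordered differences on $\zeta$ span a dense subspace of $H_\zeta$. The differences of symmetric monotone messages on $\zeta$ span a dense subspace of $H_\zeta^{\rm sym}$.
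\end{lemma}

\begin{proof}
Let each $\omega_l$ be uniform on $\{\pm1,\dots,\pm n\}$. As $n$ varies, such messages approximate every nested law.

For $z\in H_\zeta$, the number $(z,w)$ is a real-analytic function of the finite array $\log w$. Indeed, $\Phi_k$ is a polynomial in the values of $x$ and the transition probabilities, which are analytic. At most $rk$ transitions occur in each term. So $|\Phi_k|\le(1+\varepsilon)^{rk}$ on a complex neighbourhood, and the series for $(z,w)$ converges uniformly there if $t(1+\varepsilon)^{2r}<1$.

The strictly supermodular arrays $\log w_y(\omega,\sigma)$ form a nonempty open set. If $z$ is orthogonal to every ordered difference, then $(z,w_1-w_0)$ vanishes on this set, hence for all pairs. So $z=0$.

For the second claim we may assume $r\ge1$. Work in the linear space of arrays with $w(-\omega,-\sigma)=w(\omega,\sigma)$. It contains the strictly supermodular array $(\omega_1+\dots+\omega_r+\sigma)^2$, so the same argument applies. These arrays approximate every symmetric message $w$: approximate $w$ by a finite message $w'$ and use $w'(|\omega_1|,\dots,|\omega_r|,\operatorname{sgn}(\omega_1)\sigma)$.
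\end{proof}

\subsection{The minimizer is a limit of monotone messages}

Let $\Sym_\zeta$ be the set of symmetric messages on $\zeta$ with $|x|\le\tanh((d-1)\beta)$. It is compact in $H$. It contains $Rw$ for every symmetric message $w$ on $\zeta$, so by Lemma~\ref{lem:descent} the bound on $x$ does not affect the minimum of $B$. Let $\Mon_\zeta\subset\Sym_\zeta$ be the closure of the set of its monotone members.

\begin{proposition}\label{prop:mono}
The minimizer of $B$ on $\Sym_\zeta$ is unique in $H$, is a fixed point of $R$, and belongs to $\Mon_\zeta$.
\end{proposition}

\begin{proof}
Let $\nu$ minimize $B$ on one of the two compact sets $\Sym_\zeta$ and $\Mon_\zeta$. Both are preserved by $R$, so $R\nu=\nu$ in $H$ by Lemma~\ref{lem:descent}. We claim that
\begin{equation}\label{eq:stable}
(d-1)T_\nu\le1\quad\text{on }H_\zeta^{\rm sym}.
\end{equation}
Suppose that the top eigenvalue $\lambda$ on this invariant subspace exceeds $1/(d-1)$. By Lemma~\ref{lem:span} there is a symmetric monotone $Q_0$ such that $Q_0-\nu$ is not orthogonal to the top eigenspace. Put
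\[
Q_{\ell+1}=KQ_\ell\cdot(K\nu)^{d-2},\qquad\delta_\ell=Q_\ell-\nu .
\]
For $\ell\ge1$, $Q_\ell$ lies in the set over which $\nu$ minimizes, and $\delta_\ell=T_\nu^\ell\delta_0$ in $H$. By \eqref{eq:T}, $\delta_\ell\to0$, and $\delta_\ell/\|\delta_\ell\|$ converges to a top eigenvector $z$.

Expand $B(Q_\ell)$ using \eqref{eq:p0}, and bound the terms of degree at least three by \eqref{eq:tri}:
\[
B(Q_\ell)-B(\nu)=\frac d2\bigl(1-(d-1)\lambda+o(1)\bigr)\|\delta_\ell\|^2+O\bigl(\|\delta_\ell\|\,\|(K\delta_\ell)^2\|_1\bigr).
\]
Since $|\delta_\ell|\le2$, every $y\in\A_0$ satisfies
\[
\frac{\|(K\delta_\ell)^2\|_1}{\|\delta_\ell\|}\le|y|\,\|\delta_\ell\|+2\,\Bigl\|\frac{\delta_\ell}{\|\delta_\ell\|}-y\Bigr\|\longrightarrow2\|z-y\| .
\]
The limit can be made arbitrarily small, so the error term is $o(\|\delta_\ell\|^2)$. Thus $B(Q_\ell)<B(\nu)$ for large $\ell$, a contradiction. This proves \eqref{eq:stable}.

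Now take any minimizer on $\Sym_\zeta$ and any minimizer on $\Mon_\zeta$. By \eqref{eq:p0} and \eqref{eq:stable}, Proposition~\ref{prop:unique}(a) applies, so they coincide.
\end{proof}

\subsection{The field excites the top mode}

\begin{proposition}\label{prop:PF}
Let $\nu\in\Mon_\zeta$, and let $\rho$ be the norm of $T_\nu$ on $H_\zeta$. Then
\[
(s_\nu,T_\nu^\ell s_\nu)\ge c\,\rho^{\ell+3}\qquad(\ell\ge0),
\]
where $c$ does not depend on the grid.
\end{proposition}

\begin{proof}
By \eqref{eq:cont}, the left side is continuous in $\nu$ and $\rho$ is lower semicontinuous. So we may assume that $\nu$ is monotone and $\rho>0$.

Let $A$ be multiplication by $K\nu$. It is a self-adjoint contraction for $(\cdot,\cdot)_1$. Let $\delta\ne0$ be an ordered difference and put $v=K\delta$. Then $A^{d-1}v$ is an ordered difference of messages with $|x|\le\tanh(d\beta)$. Lemma~\ref{lem:dom} gives
\[
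(s_\nu,\delta)=\Phi_1(A^{d-1}v)\ge c\,\|A^{d-1}v\|_1 .
\]
Since $2d-2\le3(d-2)$, Jensen's inequality for the spectral measure of $v$ gives
\[
\|A^{d-1}v\|_1^2\ge(v,A^{3(d-2)}v)_1\ge\frac{(v,A^{d-2}v)_1^3}{\|v\|_1^4}\ge\frac{(\delta,T_\nu\delta)^3}{\|\delta\|^4}.
\]
Hence $(s_\nu,\delta)\ge c\,(\delta,T_\nu\delta)^{3/2}/\|\delta\|^2$.

By Lemma~\ref{lem:span}, some ordered difference $\delta_0$ is not orthogonal to the top eigenspace. Every $T_\nu^j\delta_0$ is an ordered difference, and after normalization these converge to a unit top eigenvector $z$. So $(s_\nu,z)\ge c\rho^{3/2}$. Since $T_\nu\ge0$, the claim follows.
\end{proof}

\section{Marginality at the first level}\label{sec:marginal}

For each $r$, minimize $B$ jointly over exponents $1/r\le\zeta_1\le\dots\le\zeta_r\le1$ and symmetric messages. As for $\Sym_\zeta$, compactness gives a minimizer $\nu_r$. Then
\begin{equation}\label{eq:tof}
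B(\nu_r)\to f .
\end{equation}
Indeed, the convex combination in a symmetric trial can be replaced by a new first level with a small exponent. As that exponent tends to zero, the first step of \eqref{eq:rec} tends to an ordinary average.

Reduce the exponents of $\nu_r$ to a grid. Call the message $\nu_r(\omega_1,\cdot)$ on the remaining levels its \emph{label}. If almost all labels coincide in $H$, delete the first level, and repeat. Let $\zeta$ be the resulting grid. Then $\nu_r$ minimizes $B$ on $\Sym_\zeta$, so Proposition~\ref{prop:mono} applies to it.

\begin{proposition}\label{prop:first}
The norm $\rho_r$ of $T_{\nu_r}$ on $H_\zeta$ is at least $\theta_*$.
\end{proposition}

\begin{proof}
Write $\nu=\nu_r$ and $\rho=\rho_r$. If $\zeta$ is empty, then $\nu$ is constant, $T_\nu=K$, and $\rho=t\ge\theta_*$.

Otherwise put $\mu=\zeta_1$, and let $P$ be the law of the label $\lambda$. We may take $P$ invariant under $*$. For messages on the remaining levels define
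\[
k(\lambda,\lambda')=e^{\mu\psi(\lambda\cdot K\lambda')},\qquad\kappa(\lambda)=\int k(\lambda,\lambda')\,P(\dd\lambda').
\]
Tilt $P$ by $\kappa$, and multiply each label by a suitable constant times $\kappa(\lambda)^{-1/\mu}$. This does not change the normal form of $\nu$, and it makes $\kappa=1$ on the support of $P$. All kernels below are continuous on a compact space of labels.

Let $\lambda_1,\dots,\lambda_d$ be independent with law $P$. Let $Z$ be $e^{\mu\psi(K\lambda_1\cdots K\lambda_d)}$ divided by its mean. Put
\[
Z_j=\E[Z\mid\lambda_1,\dots,\lambda_j],\qquad S_j=\E Z_j\log Z_j,\qquad I=\E\,k(\lambda_1,\lambda_2)\log k(\lambda_1,\lambda_2).
\]

\emph{Step 1: optimality.} Increasing $\zeta_1$ slightly is allowed in the minimization. The derivative of $B$ in $\zeta_1$, with $P$ and the labels fixed, is $\mu^{-2}(S_d-\frac d2I)$. Hence
\begin{equation}\label{eq:s1}
S_d\ge\tfrac d2\,I .
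\end{equation}

\emph{Step 2: the fixed point.} Since $R\nu=\nu$ in $H$, the difference $\psi(\lambda\cdot KR\nu)-\psi(\lambda\cdot K\nu)$ does not depend on $\lambda$. So $Z_1$ is proportional to $\kappa$. Thus $Z_1=1$ and $S_0=S_1=0$.

Let $\hat\lambda=K\lambda_1\cdots K\lambda_{d-1}$, which is the label of $R\nu$. Then $Z/Z_{d-1}=k(\hat\lambda,\lambda_d)/\kappa(\hat\lambda)$, and so
\[
S_d-S_{d-1}=\frac{1}{\E\kappa(\hat\lambda)}\,\E\Bigl[k(\hat\lambda,\lambda_d)\log\frac{k(\hat\lambda,\lambda_d)}{\kappa(\hat\lambda)}\Bigr].
\]
Multiplying $\hat\lambda$ by a scalar multiplies $k$ and $\kappa$ by the same factor. Hence, for fixed $P$, the right side depends only on the nested law of the normal form of $R\nu$. By Lemma~\ref{lem:basic}(iv) we may replace $\hat\lambda$ by $\lambda_1$. This gives
\begin{equation}\label{eq:s2}
S_d-S_{d-1}=I .
\end{equation}

\emph{Step 3: positive kernels.} Let $w$ be a message with first exponent $\mu$ and label law $Q$. Suppose that
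\[
e^{\mu\psi(AA'^*)}=1-g(A,A')
\]
integrates to one against $Q$ in each label. For a bounded $\varphi$ of mean zero, let $w_\varepsilon$ have label law $(1+\varepsilon\varphi)Q$. By \eqref{eq:rec},
\begin{equation}\label{eq:tilt}
0\le\|w_\varepsilon-w\|_1^2=-\frac1\mu\log\Bigl(1-\varepsilon^2\iint g(A,A')\varphi(A)\varphi(A')\,\dd Q\,\dd Q\Bigr).
\end{equation}
Since $g$ also annihilates constants, it is a positive semidefinite kernel. It is less than $1$ on the diagonal, so $\sup|g|<1$.

Apply this to $A=K\lambda_1\cdots K\lambda_{d/2}$ and $A'=(K\lambda_{d/2+1}\cdots K\lambda_d)^*$, which are independent with the same law. We first tilt that law by $Z_{d/2}$ and rescale the labels, as above. We obtain
\[
Z=Z_{d/2}(A)\,Z_{d/2}(A')\,\bigl(1-y(A)\cdot y(A')\bigr),
\]
where $y$ takes values in a ball of radius less than one in a Hilbert space, and $\E[Z_{d/2}\,y]=0$.

Now condition on $i$ labels of the first half and $j$ of the second. The same product formula holds with $Z_i$, $Z_j$ and $y_i=\E[Z_{d/2}\,y\mid\lambda_1,\dots,\lambda_i]/Z_i$. We use the series
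\begin{equation}\label{eq:series}
(1-g)\log(1-g)=-g+\sum_{n\ge2}\frac{g^n}{n(n-1)} .
\end{equation}
The linear term has mean zero. So for $0\le i,j\le d/2$,
\begin{equation}\label{eq:hankel}
S_{i+j}=S_i+S_j+Y_i\cdot Y_j,\qquad Y_i=\bigoplus_{n\ge2}\frac{\E[Z_i\,y_i^{\otimes n}]}{\sqrt{n(n-1)}} .
\end{equation}

\emph{Step 4: convexity.} Let $\phi(u)=\E S_{\mathrm{Bin}(d,u)}$, and let $D$ be the forward difference. Then
\[
\phi''''(u)=d(d-1)(d-2)(d-3)\,\E(D^4S)_{i+j},
\]
where $i,j$ are independent $\mathrm{Bin}(d/2-2,u)$ variables. By \eqref{eq:hankel}, $(D^4S)_{i+j}=D^2Y_i\cdot D^2Y_j$. The expectation is therefore a squared norm, and $\phi''''\ge0$.

By Step~2, $\phi(0)=\phi'(0)=0$, $\phi''(0)=d(d-1)S_2$ and $\phi'(1)=dI$. Integration by parts gives
\[
S_d=\phi(1)=\frac{\phi'(1)}3+\frac{\phi''(0)}6-\frac16\int_0^1u(1-u)^2\phi''''(u)\,\dd u\le\frac{dI}3+\frac{d(d-1)S_2}6 .
\]
With \eqref{eq:s1} this yields
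\begin{equation}\label{eq:s4}
I\le(d-1)S_2 .
\end{equation}

\emph{Step 5: comparison with $T_\nu$.} Write $k(\lambda,\lambda'^*)=1-g_0$ and $Z_2(\lambda,\lambda'^*)=1-g_1$. Both kernels $g_0,g_1$ annihilate constants. Tilt $P$ by $1+\varepsilon\varphi$ and put $\delta=\nu_\varepsilon-\nu\in H_\zeta$. As in \eqref{eq:tilt},
\[
\|\delta\|^2=-\frac1\mu\log\Bigl(1-\varepsilon^2\!\iint g_0\varphi\varphi\Bigr),\qquad
(\delta,T_\nu\delta)=-\frac1\mu\log\Bigl(1-\varepsilon^2\!\iint g_1\varphi\varphi\Bigr).
\]
Letting $\varepsilon\to0$ shows that $g_1$ and $\rho g_0-g_1$ are positive semidefinite. By the Schur product theorem, so is $\rho^ng_0^n-g_1^n$. Hence $\E g_1^n\le\rho^2\,\E g_0^n$ for $n\ge2$, and \eqref{eq:series} gives $S_2\le\rho^2I$.

Finally $I>0$, since otherwise $g_0=0$ and all labels coincide in $H$. Now \eqref{eq:s4} gives $(d-1)\rho^2\ge1$.
\end{proof}

\begin{theorem}[The marginal mode]\label{thm:mode}
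There are $\rho\in[\theta_*,t]$, $c_0>0$ and an odd unit vector $z\in H$ with the following property. Along every sequence of symmetric trials with $B(\nu)\to f$,
\[
T_\nu z\to\rho z,\qquad(s_\nu,z)\to c_0 .
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:unique}(b), all such sequences converge in $H$ to the same point. By \eqref{eq:cont}, $s_\nu$ converges to an odd vector $s$, and $T_\nu$ converges strongly to an operator $T\ge0$ that commutes with $*$.

Use the sequence $\nu_r$, as \eqref{eq:tof} allows, and pass to a subsequence with $\rho_r\to\rho\in[\theta_*,t]$. Propositions~\ref{prop:mono} and~\ref{prop:PF} give
\[
c\,\rho^{\ell+3}\le(s,T^\ell s)\le\rho^\ell\qquad(\ell\ge0).
\]
So the spectral measure of $s$ is supported in $[0,\rho]$ and has an atom at $\rho$. Let $z$ be the normalized projection of $s$ onto that eigenspace.
\end{proof}

We show below that $\rho=\theta_*$.

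\section{The phase boundary}\label{sec:boundary}

\subsection{Proof of Theorem~\ref{thm:main}(a)}

Fix a graph and two vertices $u,v$. Let $U(J)$ be bounded, and suppose that the gauge transformation $J_{xy}\mapsto\tau_x\tau_yJ_{xy}$ multiplies it by $\tau_u\tau_v$. Nishimori's identity~\cite{Nishimori} gives $\E U=\E[U\gibbs{\sigma_u\sigma_v}_{\rm N}]$, where $\gibbs{\cdot}_{\rm N}$ is the zero-field Gibbs measure with $\tanh\beta=\theta$. The information-percolation bound~\cite{AB,PW} states that $\E\gibbs{\sigma_u\sigma_v}_{\rm N}^2$ is at most the probability that $u$ and $v$ are connected in bond percolation with parameter $\theta^2$. Hence
\[
|\E U|\le\|U\|_\infty\,\mathbb P_{\theta^2}(u\leftrightarrow v)^{1/2}.
\]
For $\theta\le\theta_*$, percolation on the $d$-regular tree has no infinite cluster. The random graph converges locally to this tree. So the connection probability tends to zero for the endpoints of $e$ in $G-e$, and also for a uniform pair of vertices in $G$. The first case shows that \eqref{eq:order} tends to zero, and with \eqref{eq:MP} this gives $F_N(\theta,0)\to f$. The second gives $\E\gibbs{m^2}\to0$.\qed

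\subsection{The envelope}

With the notation of Proposition~\ref{prop:cavity}, put $g_n=\FF_n/n-f$ and $V_n=\E\|\xi\|^2$. By \eqref{eq:c2}, $g_n$ is nondecreasing in $\theta$ up to $o(1)$. Since $F_n$ is even and convex in $h$, \eqref{eq:MP} then gives $g_n\ge-o(1)$.

\begin{lemma}\label{lem:HL}
For $0\le\theta<\theta'\le1$ and $h\in[0,1]$,
\[
g_n(\theta',0)\ge g_n(\theta,h)-\frac{Ch^2}{\theta'-\theta}-o(1).
\]
\end{lemma}

\begin{proof}
Follow the segment from $(\theta,h)$ to $(\theta',0)$, and put $v=h/(\theta'-\theta)\ge h$. By \eqref{eq:c2}, on this segment
\[
\partial_\theta g_n-v\,\partial_hg_n\ge\tfrac d2V_n-Cv\bigl(\sqrt{V_n}+h\bigr)-o(1)\ge-Cv^2-o(1).
\]
Integrate.
\end{proof}

Taking $\theta'=\theta_*$ and using Theorem~\ref{thm:main}(a), we obtain the envelope
\begin{equation}\label{eq:env}
g_n(\theta,h)\le\frac{Ch^2}{\theta_*-\theta}+o(1)\qquad(\theta<\theta_*).
\end{equation}
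This is the upper bound in Theorem~\ref{thm:chi}.

\subsection{The susceptibility}

Let $\rho$, $c_0$ and $z$ be as in Theorem~\ref{thm:mode}, and put
\[
\theta_0=\frac1{(d-1)\rho}\le\theta_* .
\]

\begin{lemma}[Linear response]\label{lem:response}
For every sufficiently small $\Delta>0$ there is $\varepsilon>0$ with the following property. Let $|\theta-\theta_0|\le3\Delta$ and $0<h\le\varepsilon$, and let $\nu$ be a trial with
\[
B(\bar\nu)\le f+\varepsilon,\qquad\|\xi\|\le\varepsilon,\qquad\|\nu-e_h(K\nu_\theta)^{d-1}\|\le h^2 .
\]
Then $\|\xi\|\ge ch/\Delta$.
\end{lemma}

\begin{proof}
Choose an odd $y\in\A_0$ with $\|y-z\|\le\Delta$. Expand $e_h(K\bar\nu+\theta K\xi)^{d-1}$ in powers of $e_h-1$ and $K\xi$, and pair it with $y$. The term of order zero is symmetric, so it is orthogonal to $y$. Terms with at least two small factors are bounded by \eqref{eq:tri}. Since $(y,\nu)=(y,\xi)$, we get
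\[
(y,\xi)=(d-1)\theta\,(T_{\bar\nu}y,\xi)+h\,(y,s_{\bar\nu})+O\bigl(|y|(\|\xi\|^2+h^2)\bigr).
\]
For small $\varepsilon$, Theorem~\ref{thm:mode} gives $\|T_{\bar\nu}y-\rho y\|\le3\Delta$ and $(y,s_{\bar\nu})\ge c_0/2$. Also $|1-(d-1)\theta\rho|\le C\Delta$. Therefore
\[
C\Delta\|\xi\|\ge\frac{c_0h}2-C|y|\,\varepsilon\,(\|\xi\|+h).
\]
Take $\varepsilon$ so small that $C|y|\varepsilon\le\Delta$.
\end{proof}

\begin{proposition}\label{prop:blowup}
For every sufficiently small $\Delta>0$ there is $h_0>0$ such that
\[
\liminf_Ng_N(\theta_0-\Delta,h)\ge\frac{ch^2}\Delta\qquad(0<h\le h_0).
\]
\end{proposition}

\begin{proof}
Let $C_1\ge1$ be at least the constant in \eqref{eq:c1}.

\emph{Step 1: a typical size.} Choose $n$ uniformly from the integers in $[N-\Delta N/C_1,N)$, and choose $\theta$ uniformly from $[\theta_0-3\Delta,\theta_0-2\Delta]$. Let $\E'$ average over $n$, $\theta$ and the random trial.

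On this range, $-o(1)\le g_n\le Ch^2/\Delta+o(1)$ by \eqref{eq:env}. Integrate \eqref{eq:c2} in $\theta$, and sum \eqref{eq:c1} in $n$. This gives
\[
\E'\|\xi\|^2\le\frac{Ch^2}{\Delta^2}+o(1),\qquad\E'\bigl[B(\bar\nu)-f\bigr]\le\frac{Ch^2}{\Delta^2}+o(1).
\]
Recall that $B(\bar\nu)\ge f$. By Markov's inequality and \eqref{eq:c3}, the hypotheses of Lemma~\ref{lem:response} hold with probability at least $1/2$, provided $h\le h_0(\Delta)$ and $N$ is large. Hence $\E'\|\xi\|^2\ge ch^2/\Delta^2$. By \eqref{eq:c2}, some size $n_0$ in the window satisfies
\begin{equation}\label{eq:n0}
g_{n_0}(\theta_0-2\Delta,h)\ge\frac{ch^2}\Delta-o(1).
\end{equation}

\emph{Step 2: passing to size $N$.} Put $\vartheta_n=\theta_0-2\Delta+C_1(n-n_0)/N$, so that $\vartheta_N\le\theta_0-\Delta$. At each step, first increase the bias and then the size. With $V=V_n(\vartheta_{n+1},h)$, Proposition~\ref{prop:cavity} gives
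\[
\FF_{n+1}(\vartheta_{n+1},h)-\FF_n(\vartheta_n,h)\ge\frac{C_1dn}{2N}\,V+f-C_1(V+h^2)-o(1)\ge f-C_1h^2-o(1),
\]
because $dn\ge2N$. Sum over $n_0\le n<N$, and use \eqref{eq:n0} and monotonicity in $\theta$. We obtain
\[
g_N(\theta_0-\Delta,h)\ge\frac{ch^2}\Delta-\Delta h^2-o(1),
\]
which proves the claim for small $\Delta$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main}(b) and~\ref{thm:chi}}

Proposition~\ref{prop:blowup} and \eqref{eq:env} give $c/\Delta\le C/(\theta_*-\theta_0+\Delta)$ for all small $\Delta$. Hence $\theta_0=\theta_*$, that is, $\rho=\theta_*$. Proposition~\ref{prop:blowup} is now the lower bound in Theorem~\ref{thm:chi}.

Let $\theta>\theta_*$. Lemma~\ref{lem:HL}, applied from $(\theta_*-\Delta,h)$ to $(\theta,0)$, gives
\[
\liminf_NF_N(\theta,0)-f\ge h^2\Bigl(\frac c\Delta-\frac C{\theta-\theta_*}\Bigr)\qquad(0<h\le h_0(\Delta)).
\]
The right side is positive when $\Delta$ is small.\qed

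\section{Discussion}\label{sec:disc}

\paragraph{Where the hypotheses enter.} Regularity of the graph and the equality $|J_e|=1$ make all vertices equivalent up to gauge. One operator $T$ then governs two instabilities: the glassy one, through $(d-1)\rho^2$, and the ferromagnetic one, through $(d-1)\theta\rho$. Marginality of the first fixes the threshold of the second. Evenness of $d$ is used whenever a vertex is split. Positive temperature is used in the bound $t<1$ and in Lemma~\ref{lem:dom}.

\paragraph{Open problems.}
\begin{itemize}
\item \emph{Magnetization.} Prove that $\liminf_N\E\gibbs{m^2}>0$ for $\theta>\theta_*$. We have not excluded that the gain of free energy there is carried only by odd multi-overlaps of three or more replicas. A natural first step is to show that the eigenvalue $\theta_*$ is simple and isolated.
\item \emph{Odd degree.} We expect both theorems to hold for every $d\ge3$. For odd $d$ the integrand in \eqref{eq:p2} need not have a sign.
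\item \emph{Zero temperature.} Our constants degenerate as $\beta\to\infty$. Does the ground-state energy also leave its unbiased value exactly at $\theta_*$?
\end{itemize}

\appendix
\section{Proof of Proposition~\ref{prop:cavity}}\label{app}

\subsection{The structure theorem}

A trial $\nu$ in normal form defines an array of spins $(X_i^\ell)$ as follows. Each site $i$ receives an independent message from $\nu$ and an independent copy of $(x_\alpha)$ on a common cascade. Each replica $\ell$ samples a leaf. The spins are then independent, with the corresponding means.

We use the following case of~\cite[Theorem~1.1]{PanFdS}. Let $(X_i^\ell)$ be a separately exchangeable array of signs, and let $\gibbs\cdot$ denote the average over its replicas. Suppose that it satisfies the Franz--De Sanctis identities
\begin{equation}\label{eq:FdS}
\E\frac{\gibbs{U\,\varphi(X_L^1)\prod_{\ell\le k}b(X_L^\ell)}}{\gibbs{b(X_L)}^k}=\E\gibbs U\;\E\frac{\gibbs{\varphi(X_L)\,b(X_L)}}{\gibbs{b(X_L)}}
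\end{equation}
for every $k\ge1$, every finite set $L$ of sites, all functions $\varphi$ and $b>0$ on $\{\pm1\}^L$, and every function $U$ of the first $k$ replicas at finitely many sites outside $L$. Then its law is a weak limit of laws defined by trials.

The trials in~\cite{PanFdS} may be continuous mixtures and may have $|x|=1$. They are weak limits of ours.

\subsection{The perturbed graph}

Enumerate the triples $(|L|,b,\varphi)$ with rational values, and keep the first $q$. Here $q=q_N\to\infty$ so slowly that every error below of the form $C(q)N^{-a}$, with $a>0$, tends to zero. For each triple $p$, choose a parameter $\eta_p$ uniformly from $[0,1/q]$.

Given base values $(n,M)$, add to each an independent uniform integer from $[0,\sqrt N]$. Take that many vertices, each with $d$ half-edges, and a uniform partial matching with that many edges. Give the edges couplings of mean $\theta$ and the vertices the field $h$. For each triple $p$, attach a Poisson$(N^{3/4})$ number of factors $be^{\eta_p\varphi}$, each to $|L|$ uniformly chosen free half-edges. Cap these numbers at $2N^{3/4}$; the cap is reached with superpolynomially small probability.

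Let $\FF(n,M)$ be the expected log partition function, and put
\[
\FF_n=\FF\bigl(n,\,dn/2-\lceil N^{7/8}\rceil\bigr).
\]
Of order $N^{7/8}$ half-edges remain free. Completing the matching and removing the factors shows that $\FF_n=nF_n+o(N)$.

Sample free half-edges independently, and let $X_i^\ell$ be the spin at the $i$th one in replica $\ell$. For fixed $\eta=(\eta_p)$, a bounded shift of $(n,M)$ changes the law of the model by $o(1)$ in total variation. So it changes the law of this array by $o(1)$.

\subsection{The identities}

The argument is the standard one; compare~\cite[Appendix~A]{PanFdS}. Let $\Xi$ be the log partition function at fixed $\eta$. Bounded differences for the matching and the couplings, together with the variances of the counts, give $\E|\Xi-\E\Xi|\le C(q)\sqrt N$.

Let $\mathcal H_p$ be the sum of $\varphi$ over the factors of type $p$. Then $\Xi$ is convex in $\eta_p$, its derivative $\gibbs{\mathcal H_p}$ is at most $C(q)N^{3/4}$ in absolute value, and its second derivative is the Gibbs variance of $\mathcal H_p$. Integrating in $\eta_p$ bounds the mean of this variance by $C(q)N^{3/4}$. Comparing the derivative with difference quotients of step $N^{-1/8}$ bounds the fluctuations of $\gibbs{\mathcal H_p}$. On average over $\eta$ we get
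\[
\E\gibbs{|\mathcal H_p-\E\gibbs{\mathcal H_p}|}\le C(q)N^{5/8}=o(N^{3/4}).
\]
Consequently $\E\gibbs{U\mathcal H_p(\sigma^1)}=\E\gibbs U\,\E\gibbs{\mathcal H_p}+o(N^{3/4})$. The Poisson size-biasing formula rewrites each sum over factors as $N^{3/4}$ times the contribution of one extra factor. This gives \eqref{eq:FdS} up to $o(1)$, with $be^{\eta_p\varphi}$ in place of $b$. Since $\eta_p\to0$, that replacement costs $o(1)$.

By compactness and the structure theorem, for $\eta$ outside a set of measure $o(1)$, the law of the array is within $o(1)$ of the law defined by some trial. Choose such a trial $\nu$ from a fixed countable dense family, and choose it arbitrarily for the remaining $\eta$. This is the random trial of the proposition.

\subsection{The increments}

Each quantity below is the expectation of a continuous function of finitely many Gibbs averages at finitely many sampled sites. By polynomial approximation it is uniformly continuous in the law of the array. So, up to $o(1)$, it can be evaluated on $\nu$ by the cascade representation of $\psi$.

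Adding one edge changes $\FF$ by $\E\psi(\nu\cdot K\nu_\theta)+o(1)$. A given vertex is fully matched to other vertices with probability $1-O(N^{-1/8})$. On this event, deleting it leaves the model with one vertex and $d$ edges fewer, and its edges end at uniformly chosen free half-edges. The complementary event can be repaired by a bounded number of switchings, so it contributes $o(1)$. Adding a vertex with $d$ edges and removing $d/2$ edges therefore gives
\begin{equation}\label{eq:incr}
\FF_{n+1}-\FF_n=\E\Bigl[\psi\bigl(e_h(K\nu_\theta)^d\bigr)-\frac d2\,\psi(\nu\cdot K\nu_\theta)\Bigr]+o(1).
\end{equation}
At $\theta=h=0$ the bracket is $B(\bar\nu)$.

In general, $\psi(\nu\cdot K\nu_\theta)=\psi(\bar\nu\cdot K\bar\nu)+\theta\|\xi\|^2$. Expand the vertex term in $e_h-1$ and $K\xi$. The term $\psi(K\xi\cdot(K\bar\nu)^{d-1})$ vanishes by parity. Also, since $e_he_{-h}=1$,
\[
\psi\bigl((e_h-1)(K\bar\nu)^d\bigr)=-\tfrac12\,\psi\bigl((e_h-1)(e_{-h}-1)(K\bar\nu)^d\bigr).
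\]
So every correction has two small factors, and \eqref{eq:tri} turns \eqref{eq:incr} into \eqref{eq:c1}.

Differentiating the law of one coupling gives
\[
\frac1n\partial_\theta\FF_n=\frac d2\,\E\psi(\nu\cdot K\xi)+o(1)=\frac d2\,\E\|\xi\|^2+o(1).
\]
The left side is the mean of a bounded variable. For $\theta\le\theta_*$, changing $\theta$ by $O(1/N)$ changes the law of the couplings by $o(1)$ in total variation. This proves the continuity claim.

Deleting one vertex gives $\partial_h\FF_n/n=\E\Phi_1(e_h(K\nu_\theta)^d)+o(1)$. Since $\Phi_1((K\bar\nu)^d)=0$, \eqref{eq:tri} bounds this by $C(\E\|\xi\|+h)+o(1)$. This proves \eqref{eq:c2}.

Finally put $\nu'=e_h(K\nu_\theta)^{d-1}$. With probability $1-o(1)$, the vertex of a sampled free half-edge has its other $d-1$ half-edges matched to other vertices. Deleting it shifts $(n,M)$ by a bounded amount. At fixed $\eta$, compute $-\E\log\gibbs{1-tX_1X_2}$ in three ways: delete neither sampled vertex, one of them, or both. By Lemma~\ref{lem:basic}(i) the results are
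\[
\|\nu\|^2,\qquad(\nu',\nu),\qquad\|\nu'\|^2,
\]
each up to $o(1)$. In the third we use that \eqref{eq:rec} is additive over independent variables, so the two deleted vertices contribute $2\psi(\nu')$ to the normalization. The three results agree, so $\|\nu-\nu'\|^2=o(1)$. This proves \eqref{eq:c3}.\qed

\begin{thebibliography}{99}\small
\bibitem{AB} E.~Abbe and E.~Boix-Adser\`a, An information-percolation bound for spin synchronization on general graphs, Ann. Appl. Probab. 30 (2020).
\bibitem{ASS} M.~Aizenman, R.~Sims and S.~L.~Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, Phys. Rev. B 68 (2003), 214403.
\bibitem{BCR} C.~Berg, J.~P.~R.~Christensen and P.~Ressel, \emph{Harmonic Analysis on Semigroups}, Springer, 1984.
\bibitem{CCCST} J.~M.~Carlson, J.~T.~Chayes, L.~Chayes, J.~P.~Sethna and D.~J.~Thouless, Bethe lattice spin glass: the effects of a ferromagnetic bias and external fields. I. Bifurcation analysis, J. Stat. Phys. 61 (1990), 987--1067.
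\bibitem{CKR} T.~Castellani, F.~Krzakala and F.~Ricci-Tersenghi, Spin glass models with ferromagnetically biased couplings on the Bethe lattice: analytic solutions and numerical simulations, arXiv:cond-mat/0403053.
\bibitem{CP} A.~Coja-Oghlan and W.~Perkins, Spin systems on Bethe lattices, arXiv:1808.03440.
\bibitem{DK} Dey and Kang, preprint (2026), Remark~1.3, as reported in~\cite[Section~1]{Pei}.
\bibitem{FLT} S.~Franz, M.~Leone and F.~L.~Toninelli, Replica bounds for diluted non-Poissonian spin systems, arXiv:cond-mat/0307367.
\bibitem{Holley} R.~Holley, Remarks on the FKG inequalities, Comm. Math. Phys. 36 (1974), 227--231.
\bibitem{KR} S.~Karlin and Y.~Rinott, Classes of orderings of measures and related correlation inequalities. I, J. Multivariate Anal. 10 (1980), 467--498.
\bibitem{KT} C.~Kwon and D.~J.~Thouless, Ising spin glass at zero temperature on the Bethe lattice, Phys. Rev. B 37 (1988), 7649.
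\bibitem{LO} M.~Lelarge and M.~Oulamara, Replica bounds by combinatorial interpolation for diluted spin systems, arXiv:1708.02457.
\bibitem{Lopatto} P.~Lopatto, Full replica symmetry breaking in the Sherrington--Kirkpatrick model, arXiv:2607.11756.
\bibitem{MP} M.~M\'ezard and G.~Parisi, The Bethe lattice spin glass revisited, Eur. Phys. J. B 20 (2001), 217--233.
\bibitem{Nishimori} H.~Nishimori, Internal energy, specific heat and correlation function of the bond-random Ising model, Prog. Theor. Phys. 66 (1981), 1169--1181.
\bibitem{OAI} OpenAI, The M\'ezard--Parisi formula for diluted spin glasses, preprint (2026), github.com/openai/math.
\bibitem{PanBook} D.~Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer, 2013.
\bibitem{PanMP} D.~Panchenko, The M\'ezard--Parisi formula, arXiv:2610.39545.
\bibitem{PanFdS} D.~Panchenko, The M\'ezard--Parisi ansatz via the Franz--De Sanctis identities, arXiv:2612.20232.
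\bibitem{Parisi} G.~Parisi, The marginally stable Bethe lattice spin glass revisited, arXiv:1609.05327.
\bibitem{Pei} Y.~R.~Pei, Vertical and reentrant ferromagnetic boundaries below the Nishimori point, arXiv:2609.37479.
\bibitem{PW} Y.~Polyanskiy and Y.~Wu, Application of the information-percolation method to reconstruction problems on graphs, Math. Stat. Learn. 2 (2019).
\bibitem{Thouless} D.~J.~Thouless, Spin-glass on a Bethe lattice, Phys. Rev. Lett. 56 (1986), 1082.
\bibitem{Toulouse} G.~Toulouse, On the mean field theory of mixed spin glass--ferromagnetic phases, J. Physique Lett. 41 (1980), L447.
\bibitem{YR} A.~L.~Yuille and A.~Rangarajan, The concave--convex procedure, Neural Comput. 15 (2003), 915--936.
\bibitem{ZK} L.~Zdeborov\'a and F.~Krzakala, Statistical physics of inference: thresholds and algorithms, arXiv:1511.02476.
\end{thebibliography}
\end{document}
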